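\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}[1]{\medskip\noindent\textbf{#1.}}

\title{CAT$(-1)$ spaces for Artin groups of spherical type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every non-cyclic irreducible Artin group of spherical type acts cocompactly on a complete CAT$(-1)$ space whose point-stabilisers are, up to the centre and to finite index, the proper parabolic subgroups. The space is the completed universal cover of the projectivised complement of the mirrors, endowed with a complex hyperbolic metric. As an application, these groups are weakly hyperbolic relative to their centres and proper standard parabolic subgroups, as conjectured by Calvez and Wiest.
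\end{abstract}

\tableofcontents

\section{Introduction}

Much of what is known about the geometry of braid groups comes from their actions on hyperbolic graphs of arcs and curves in a punctured disc. For a general Artin group of spherical type there is no such disc, but there is still a family of subgroups playing the role of the subsurfaces, namely the \emph{parabolic subgroups}. So it is natural to ask whether these subgroups, together with the centre, account for all the failure of negative curvature.

Let $(W,S)$ be a finite irreducible Coxeter system of rank $n\geq 2$, and let $A$ be its Artin group, with generators $\sigma_s$, $s\in S$. For $T\subset S$, the \emph{standard parabolic subgroup} $A_T$ is generated by the $\sigma_s$, $s\in T$, and a \emph{parabolic subgroup} is a conjugate of some $A_T$. The square $\Delta^2$ of the Garside element generates a subgroup of index at most two in the centre of $A$.

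\begin{definition}
Let $X_P\subset A$ denote the union of $\langle\Delta^2\rangle$ and of the proper irreducible standard parabolic subgroups.
\end{definition}

Calvez and Wiest conjectured that the Cayley graph $\Gamma(A,X_P)$ is always hyperbolic \cite[Conjecture 4.2]{CW}. They proved this in dihedral type, and for braid groups, where the graph is quasi-isometric to a graph of arcs and the argument of \cite{HPW} applies.

In this article, we obtain a stronger conclusion: the negative curvature can be realised at every scale. Let $V$ be the complexified reflection representation of $W$ and $V^\circ$ the complement of the mirrors. Couwenberg, Heckman and Looijenga \cite{CHL} constructed a family of $W$-invariant geometric structures on $V^\circ$, depending on a parameter $c$. For $0<c<1$ they make $V^\circ$ a flat cone, and for $c$ slightly larger than $1$ they give an incomplete complex hyperbolic metric on $\PP(V^\circ)$, which we normalise to have sectional curvatures in $[-4,-1]$. For braid groups, the latter is one of the metrics of Deligne--Mostow and Thurston on the moduli space of a punctured sphere \cite{DM,Thurston}. Our main result is the following.

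\begin{thm}\label{main}
If $c>1$ is close enough to $1$, the metric completion $X$ of the universal cover of $\PP(V^\circ)$ is CAT$(-1)$. The group $A$ acts on $X$ cocompactly by isometries, with discrete orbits, and $\Delta^2$ acts trivially. Moreover,
\begin{itemize}
\item[(i)] every proper parabolic subgroup fixes a point;
\item[(ii)] every point-stabiliser contains with finite index a subgroup $Q\times\langle\Delta^2\rangle$, where $Q$ is a proper, possibly trivial, parabolic subgroup.
\end{itemize}
\end{thm}

\noindent
The conjecture follows, in all types at once:

\begin{thm}\label{weak}
The graph $\Gamma(A,X_P)$ is equivariantly quasi-isometric to $X$. In particular, it is hyperbolic.
\end{thm}

Calvez and Wiest also consider the union $X_{NP}$ of the normalisers of the proper irreducible standard parabolic subgroups. For $n\geq3$, its Cayley graph is quasi-isometric to the graph of parabolic subgroups of \cite{CGGW}, and they predict that it is strictly coarser than $\Gamma(A,X_P)$ \cite[Table 1]{CW}. We confirm this in Proposition \ref{unbounded}.

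The difficulty in Theorem \ref{main} is local. The space $X$ is an infinitely branched cover of $\PP(V)$, and its tangent cones are products of branched covers of the flat cones attached to smaller Coxeter groups. So we need:

\begin{thm}\label{cones}
For every finite irreducible Coxeter group and every $0<c<1$, the metric completion of the universal cover of the flat cone $V^\circ$ is CAT$(0)$.
\end{thm}

Curvature bounds for such branched covers were obtained by Allcock for orthogonal arrangements \cite{Allcock1}, and by Charney--Davis and Panov--Petrunin in complex dimension two \cite{CD,PP}. For the Euclidean metric on $V^\circ$, which corresponds to $c=0$, the analogous statement is \cite[Conjecture 1.4]{Allcock2}; here we only need, and only consider, positive values of $c$.

The idea of the proof is to let $c$ vary. As $c$ increases to $1$, the link of the cone keeps curvature $1$ but collapses, so that any given loop in its universal cover eventually contracts through short loops. We show that, after a suitable isotopy, \emph{no length increases} during this collapse. Bowditch's theory of short loops \cite{Bowditch} then carries the contraction back to the initial value of $c$. The monotonicity is a pointwise inequality, which we deduce from the fact that a non-zero rational $1$-form on $\PP^1$ has at least two poles, counted with multiplicity.

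\medskip
Section 2 describes the geometric structures and their local form near the mirrors. The pointwise inequality is proved in Section 3, and the isotopy is constructed in Section 4. In Section 5 we prove Theorem \ref{cones} and show that $X$ is CAT$(-1)$. The action of the Artin group is studied in Section 6, where the proofs of Theorems \ref{main} and \ref{weak} are completed.

\section{Preliminaries}

We refer to \cite{BH} for CAT$(k)$ spaces and to \cite{Humphreys} for finite Coxeter groups. Hermitian forms are linear in the first variable. Real tangent vectors to $V$ are identified with elements of $V$, and $\partial f$ is the complex-linear part of $df$.

\paragraph{Short loops.}
A loop in a metric space is \emph{shrinkable} if, for some $\ell<2\pi$, it is freely homotopic to a constant through loops of length at most $\ell$. The next theorem is due to Bowditch for locally compact spaces \cite{Bowditch}. For complete spaces, see the section of \cite{AKP} on the Hadamard--Cartan theorem, where (ii) is proved by way of (i).

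\begin{thm}\label{short}
Let $Y$ be a complete, locally CAT$(1)$ length space.
\begin{itemize}
\item[(i)] A shrinkable loop is majorised by a convex region of the unit $2$-sphere. In particular, it is homotopic to a constant through loops no longer than itself.
\item[(ii)] If every loop of length less than $2\pi$ is shrinkable, then $Y$ is CAT$(1)$.
\end{itemize}
\end{thm}

\paragraph{Dunkl connections.}
The rest of this section is essentially contained in \cite{CHL}; see also \cite{dBP}. We give proofs because the dependence on the parameter matters to us.

Let $W$ be a finite irreducible Coxeter group of rank $n\geq1$, with set of mirrors $\HH$ and Coxeter number $h=2|\HH|/n$. For $H\in\HH$, let $\alpha_H$ be a linear form of norm one with kernel $H$, and $\pi_H$ the orthogonal projection onto $H^\perp$. Set $\delta=\prod_H\alpha_H$. By Schur's lemma, $\sum_H\pi_H=\frac h2\Id$. Hence the commutative product
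\[
v\circ w=\frac2h\sum_{H\in\HH}\frac{\alpha_H(v)}{\alpha_H(z)}\,\pi_Hw
\]
on $T_zV^\circ$ has the Euler field $E(z)=z$ as its unit. We use two proportional parameters, $\kappa>0$ and
\[
c=\kappa h/2 .
\]
The \emph{Dunkl connection} on the tangent bundle of $V^\circ$ is
\[
\nabla=d-\kappa\sum_{H\in\HH}\frac{d\alpha_H}{\alpha_H}\,\pi_H,
\qquad\text{that is,}\qquad \nabla_vw=dw(v)-c\,v\circ w .
\]
It is torsion-free, invariant under $W$ and $\C^*$, and flat \cite[Section 2]{CHL}. We have $\nabla E=(1-c)\Id$, and $\nabla_Ev=-cv$ for a constant field $v$.

Let $p\in V\setminus\{0\}$. Its stabiliser is a product $W_p=W_1\times\cdots\times W_r$ of irreducible Coxeter groups of smaller rank, and $V=V_0\oplus V_1\oplus\cdots\oplus V_r$, where $V_0$ is the fixed space of $W_p$. Objects attached to $W_i$, for the same $\kappa$, carry the index $i$. By the classification, $h_i<h$. So there is $c^+>1$ such that $c_i=\kappa h_i/2<1$ for all $p$ and $i$ whenever $c\leq c^+$. We always assume $0<c\leq c^+$, and we allow ourselves to decrease $c^+$. In rank one we assume $c<1$.

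Let $\nabla'$ be the product of the trivial connection on $V_0$ and of the Dunkl connections on the $V_i^\circ$.

\begin{lemma}\label{chart}
Locally in $\kappa$, there is a $W_p$-equivariant biholomorphism $\Phi$ from a neighbourhood of $p$ to a neighbourhood of $0$, depending holomorphically on $\kappa$, such that $\Phi(p)=0$, $d\Phi_p=\Id$ and $\Phi$ carries $\nabla$ to $\nabla'$.
\end{lemma}

\pf{Proof} Translate $p$ to the origin, and let $\mathcal E$ be the Euler field centred there. Then $\nabla=\nabla'+\Theta$ with $\Theta$ holomorphic near $0$. The connection form of $\nabla'$ takes the value $-R$ on $\mathcal E$, where $R$ is $0$ on $V_0$ and $c_i$ on $V_i$. The operator $R$ commutes with $\nabla'$. Since $0<c_i<1$, the operators $k-R$ and $k-\mathrm{ad}\,R$ are invertible for all integers $k\geq1$, with inverses of norm $O(1/k)$. This remains true, uniformly, for nearby complex $\kappa$.

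Thus the equation $(\mathcal E-\mathrm{ad}\,R)F=-\Theta(\mathcal E)F$ has a unique matrix-valued power series solution with $F(0)=\Id$, which converges by the method of majorants. The equation says that $F^{-1}\nabla F=\nabla'+\Theta'$ with $\Theta'(\mathcal E)=0$. The form $\Theta'$ is a sum of meromorphic forms $\Theta'_k$ of weights $k\geq1$ under dilations. Contracting the flatness equation with $\mathcal E$ gives $(k-\mathrm{ad}\,R)\Theta'_k=0$. Hence $F^{-1}\nabla F=\nabla'$.

As $\nabla$ is torsion-free, the $V$-valued form $\theta=F^{-1}dz$ is $\nabla'$-closed, and so are its homogeneous components $\theta_1=dz,\theta_2,\ldots$ By Cartan's formula, $y_k=(k-R)^{-1}\theta_k(\mathcal E)$ satisfies $\nabla'y_k=\theta_k$. For $s\in[0,1]$ set $y^s=y_1+s\sum_{k\geq2}y_k$. Then $\nabla'y^s$ is a holomorphic field of endomorphisms, equal to the identity at $0$. Off the mirrors, the components of $y^s$ in a $\nabla'$-parallel frame are therefore local coordinates. They are affine for $\nabla'$ if $s=0$ and for $\nabla$ if $s=1$.

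The vector field $-(\nabla'y^s)^{-1}\sum_{k\geq2}y_k$ is holomorphic, $W_p$-equivariant and $O(|z|^2)$. Its flow is defined near $0$ for $s\in[0,1]$, preserves the mirrors by equivariance, and pulls the coordinates at time $s$ back to those at time $0$. We take for $\Phi$ the inverse of the time-one map. $\square$

\medskip\noindent
We call $\Phi$ the \emph{chart at $p$}, and we write $(z_0,\ldots,z_r)$ for its components.

\paragraph{Invariant Hermitian forms.}
In rank one, set $G=|z|^{-2\kappa}|dz|^2$. In higher rank, we have:

\begin{lemma}\label{form}
There is a $W$-invariant parallel Hermitian form $G$ on $TV^\circ$, real-analytic in $c$, which is positive definite for $c<1$, positive semi-definite with radical $\C E$ for $c=1$, and of signature $(n-1,1)$ for $1<c\leq c^+$. The function
\[
N=G(E,E)/(1-c)
\]
is real-analytic in $(c,z)$, and is identically $1$ for $c=1$.
\end{lemma}

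\pf{Proof} The holonomy of $\nabla$ is a representation of $\pi_1(V^\circ/W)=A$ \cite{Brieskorn}. It is analytic in $\kappa$, and for $\kappa=0$ it is the reflection representation. The chart at a generic point of a mirror shows that $\sigma_s$ acts as a complex reflection $\Id-e_s\otimes f_s$ with eigenvalue $-q$, where $q=e^{\pm i\pi\kappa}$ according to conventions. Choose the vectors $e_s$ and the covectors $f_s$ analytically in $\kappa\geq0$.

Let $s\neq t$ and let $m=m_{st}$ be the order of $st$. For small $\kappa$, if $m=2$ then commutation forces $f_s(e_t)=0$. If $m\geq3$, the plane spanned by $e_s,e_t$ is an irreducible representation of $A_{\{s,t\}}$, so $(\sigma_s\sigma_t)^m$ is scalar on it. By continuity $\sigma_s\sigma_t$ has eigenvalues $qe^{\pm2\pi i/m}$ there, and taking the trace gives $f_s(e_t)f_t(e_s)=4q\cos^2(\pi/m)$. These identities persist by analyticity. The Coxeter graph being a tree, we can rescale so that $f_s(e_t)=q^{1/2}M_{st}$, where
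\[
M_{ss}=2\cos(\pi\kappa/2),\qquad M_{st}=-2\cos(\pi/m_{st}).
\]
The least eigenvalue of $M$ is simple and equals $2\cos(\pi\kappa/2)-2\cos(\pi/h)$. It changes sign at $c=1$. In particular, the $e_s$ form a basis if $c\neq1$.

They also do if $c=1$. Otherwise there would be a non-zero parallel $1$-form on $V^\circ$. In the chart at a generic point of a mirror it is a constant form on $V_0$, so it extends holomorphically there, and then to $V$ by Hartogs' theorem. But its coefficients are homogeneous of degree $-1$, a contradiction.

Define $G(e_s,e_t)=M_{st}$. Since $f_s=q^{1/2}G(\cdot,e_s)$, this form is invariant under the holonomy, and it has the stated signature. For $c=1$ the field $E$ is parallel and $W$-invariant, so it spans the radical. Consequently, the derivative of $G(E,E)$ with respect to $c$ at $c=1$ is $(\partial_cM)(E,E)$, which is negative and independent of $z$. We conclude by multiplying $G$ by a positive constant. $\square$

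\medskip
The formulas for $\nabla E$ and $\nabla_Ev$ give
\begin{equation}\label{basic}
G_{\lambda z}(v,v)=|\lambda|^{-2c}G_z(v,v),\qquad \partial N=G(\cdot,E),\qquad \partial\bar\partial N=(1-c)G,
\end{equation}
and, along any holomorphic curve $z(t)$,
\begin{equation}\label{second}
N_{tt}=\partial N(z''-c\,z'\circ z').
\end{equation}
For $c\neq1$, the field $x=E/(1-c)$ satisfies $\nabla x=\Id$, so it is the position vector in suitable flat coordinates. For $c<1$ we set
\[
\Psi=G(x,x)=N/(1-c).
\]
Then $(V^\circ,G)$ is the Euclidean cone over $\{\Psi=1\}$ with its apex removed, and $\sqrt\Psi$ is the distance to the apex.

\begin{lemma}\label{split}
In the chart at $p$, we have
\[
G=G_0\oplus a_1G_1\oplus\cdots\oplus a_rG_r,\qquad N=\nu(c,z_0)+(1-c)\sum_{i\geq1}a_i\Psi_i,
\]
where $G_0$ is a constant Hermitian form on $V_0$, the $a_i$ are positive constants, and $G_0,a_i,\nu$ are real-analytic in their arguments, including $c$. For $c\neq1$, the field $x$ has components $(x_0,x_1,\ldots,x_r)$ with $x_0=z_0+p/(1-c)$. Finally, $N$ extends to a positive continuous function of $(c,z)$ for $z\in V\setminus\{0\}$.
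\end{lemma}

\pf{Proof} The holonomy of the loop $e^{2\pi it}z_i$ is $e^{\pm2\pi ic_i}\neq1$ on $V_i$ and is trivial on the other factors. So the factors are orthogonal. The holonomy representation of the Artin group of $W_i$ is irreducible, since its matrix $M$ is invertible and its Coxeter graph is connected. So $G$ restricts to a multiple $a_iG_i$ of $G_i$. Both forms are positive on the non-trivial eigenline of a generator, whence $a_i>0$.

The field $E-(1-c)(z_0,x_1,\ldots,x_r)$ is parallel and single-valued. Thus it is a constant vector of $V_0$, namely $p$. This gives the formulas for $x$ and $N$, with
\[
(1-c)\nu=G_0\big(p+(1-c)z_0,\,p+(1-c)z_0\big).
\]
The function $\nu$ is analytic at $c=1$ because $N$ is. By induction on the rank and homogeneity, each $\Psi_i$ extends continuously to $V_i$, so $N$ extends continuously near $p$. The extension is positive for $c<1$ and equals $1$ for $c=1$. By compactness of the unit sphere, it is positive for $c\leq c^+$ once $c^+$ is close enough to $1$. $\square$

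\section{A Hessian inequality}

In this section, $n\geq2$ and $0<c<1$. Note that $\kappa<c$, since $h\geq3$. Our goal is the following estimate.

\begin{thm}\label{inequality}
For every tangent vector $v$ to $V^\circ$, we have $|G(v\circ v,E)|\leq G(v,v)$.
\end{thm}

By continuity, it suffices to consider $v\in V^\circ$, based at a point $z$ such that the line $z+tv$ meets the mirrors at pairwise distinct parameters $t_H$. Set
\[
\psi(t)=\Psi(z+tv),\qquad f(t)=G_{z+tv}(v,v).
\]
By (\ref{basic}) and (\ref{second}), $\psi_{t\bar t}=f$ and $\psi_{tt}=-\frac c{1-c}G(v\circ v,E)$. So we have to prove that
\begin{equation}\label{goal}
|\psi_{tt}|\leq\frac c{1-c}\,\psi_{t\bar t}.
\end{equation}
Equality holds for the functions $|t-s|^{2-2c}$, and we will show that $\psi$ behaves like a positive superposition of them.

By Lemma \ref{split}, near $t_H$ we have $C^{-1}|w|^2\leq G(w,w)\leq C|t-t_H|^{-2\kappa}|w|^2$ for all $w\in V$. As $\psi$ is continuous, it follows that $\psi_{t\bar t}=f$ also holds in the sense of distributions on $\C$. At infinity $\psi=|t|^{2-2c}\Psi(v+z/t)$, so the derivatives of $\psi$ of order at least two are $O(|t|^{-2c})$.

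Let $\LL$ be the $(1-c)$-th power of the non-negative Laplacian of $\C$. Recall \cite{Landkof} that
\[
\LL g(s)=C\ \mathrm{p.v.}\!\int_\C\big(g(s)-g(t)\big)|t-s|^{2c-4}\,dA(t)
\]
with $C>0$. The operators $e^{-\tau\LL}$ are convolutions with probability densities, whose integral over $\tau\in(0,\infty)$ is a positive multiple of $|t|^{-2c}$.

The next lemma is the key point. Its proof is a Hodge-theoretic sign argument, of the kind used in \cite{DM} to compute signatures.

\begin{lemma}\label{positive}
We have $\LL f(s)\geq0$ for every $s\in\C$ distinct from the $t_H$.
\end{lemma}

\pf{Proof} Set $\tau=t-s$, and let $\Sigma$ be $\PP^1$ with $s$ and the $t_H$ removed. On the trivial bundle $\Sigma\times V$, consider the flat connection
\[
D=d-\kappa\sum_H\frac{dt}{t-t_H}\,\pi_H+c\,\frac{dt}{\tau}.
\]
Its residues add up to zero, so it is regular at $\infty$. It preserves the metric $|\tau|^{2c}G$. For a square-integrable $V$-valued $1$-form $\omega$, set
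\[
I(\omega)=\frac i2\int_\Sigma\langle\omega\wedge\omega\rangle=\|\omega^{1,0}\|^2-\|\omega^{0,1}\|^2 .
\]

We claim that $I(\omega)\leq0$ if $\omega$ is smooth and $D$-closed. A square-integrable holomorphic $V$-valued $1$-form on $\Sigma$ extends over the $t_H$, and has at most a simple pole at $s$ because $c<1$. So it vanishes. By Weyl's lemma, this means that the forms $(D\beta)^{1,0}$, with $\beta$ smooth and compactly supported in $\Sigma$, are dense among square-integrable $(1,0)$-forms. By Stokes' formula,
\[
I(\omega)=I(\omega-D\beta)\leq\|(\omega-D\beta)^{1,0}\|^2,
\]
and the claim follows.

Now consider $\theta=v\,\tau^{-2}dt$, which is holomorphic on $\Sigma$. On a small disc $|\tau|\leq\epsilon$, write $v=\sum_{k\geq0}v_k\tau^k$ in a $\nabla$-parallel unitary frame. There $\theta=D\zeta$, with
\[
\zeta=\sum_{k\geq0}\frac{v_k\,\tau^{k-1}}{k+c-1}.
\]
Let $\chi$ be a cut-off function supported in the open disc and equal to $1$ near $s$. Then $\omega=\theta-D(\chi\zeta)$ is closed and square-integrable. The exterior of the disc contributes $\int_{|\tau|>\epsilon}f|\tau|^{2c-4}dA$ to $I(\omega)$. By Stokes' formula, the disc contributes
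\[
\pi\sum_{k\geq0}\frac{|v_k|^2\epsilon^{2(k+c-1)}}{k+c-1}
=-f(s)\int_{|\tau|>\epsilon}|\tau|^{2c-4}dA+\mathrm{p.v.}\!\int_{|\tau|<\epsilon}\big(f-f(s)\big)|\tau|^{2c-4}dA,
\]
where we used that the mean of $f$ on the circle $|\tau|=\rho$ is $\sum|v_k|^2\rho^{2k}$. Therefore $\LL f(s)=-C\,I(\omega)\geq0$. $\square$

\pf{Proof of Theorem \ref{inequality}} We first check that $\LL f\geq0$ as a distribution on $\C$. Let $g\geq0$ be a test function, and let $\chi_\epsilon$ be a sum of standard cut-off functions at scale $\epsilon$ around the $t_H$. By Lemma \ref{positive}, $\int f\,\LL((1-\chi_\epsilon)g)\geq0$. On the other hand,
\[
|\LL(\chi_\epsilon g)(t)|\leq C\sum_H\epsilon^2(\epsilon+|t-t_H|)^{2c-4},
\]
so $\int f\,\LL(\chi_\epsilon g)=O(\epsilon^{2c-2\kappa})$ tends to zero. Thus $\int f\,\LL g\geq0$.

Let $\tilde\psi$ and $\tilde f$ be the convolutions of $\psi$ and $f$ with a non-negative compactly supported mollifier. Then $\tilde f$ and its derivatives tend to zero at infinity, and $\LL\tilde f\geq0$. Letting $T\to\infty$ in $\tilde f-e^{-T\LL}\tilde f=\int_0^Te^{-\tau\LL}\LL\tilde f\,d\tau$, we get
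\[
\tilde f=|t|^{-2c}*\mu
\]
for a continuous function $\mu\geq0$. Since $\tilde f=O(|t|^{-2c})$, Fatou's lemma shows that $\mu$ is integrable.

The function $|t|^{2-2c}/(1-c)^2$ has $t\bar t$-derivative $|t|^{-2c}$ and $tt$-derivative
\[
k(t)=-\frac c{1-c}\,\frac{\bar t}{t}\,|t|^{-2c}.
\]
So $k*\mu$ and $\tilde\psi_{tt}$ have the same $\bar t$-derivative, namely $\tilde f_t$. Moreover $|k*\mu|\leq\frac c{1-c}\tilde f$, so both functions tend to zero at infinity. By Liouville's theorem they are equal, whence $|\tilde\psi_{tt}|\leq\frac c{1-c}\tilde f$. Letting the mollifier tend to a Dirac mass gives (\ref{goal}). $\square$

\section{Shrinking the links}

Let $n\geq2$. Let $\Sp$ be the sphere $(V\setminus\{0\})/\R_{>0}$ and $\Sp^\circ=V^\circ/\R_{>0}$. For $c<1$, identifying $\Sp^\circ$ with $\{\Psi=1\}\cap V^\circ$ gives it a metric $g_c$ of constant curvature $1$. This section is devoted to the following statement.

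\begin{thm}\label{shrink}
Let $0<c_0<1$. There is a smooth isotopy $(F_c)_{c_0\leq c\leq1}$ of $\Sp^\circ$, starting at the identity, with the following properties. If $\ell_c(\gamma)$ denotes the $g_c$-length of $F_c\circ\gamma$, then:
\begin{itemize}
\item[(i)] $\frac{1-c'}{1-c}\,\ell_c(\gamma)\leq\ell_{c'}(\gamma)\leq\ell_c(\gamma)$ for every path $\gamma$ and $c_0\leq c\leq c'<1$;
\item[(ii)] $\ell_c(\gamma)\to0$ as $c\to1$, uniformly on $C^1$-compact families of paths.
\end{itemize}
\end{thm}

The isotopy is produced by Moser's method \cite{Moser}. Set
\[
\varphi=\frac{\log N}{1-c},\qquad b=\partial\bar\partial\varphi,\qquad\eta=\im\partial\varphi,\qquad u=\partial_c\varphi .
\]
By Lemma \ref{form}, these are real-analytic in $(c,z)$, \emph{including at $c=1$}. We have $\varphi(\lambda z)=\varphi(z)+\log|\lambda|^2$, so $b,\eta,u$ are invariant under $\C^*$, and $\partial\varphi(E)=1$. Call a vector \emph{horizontal} if it lies in the kernel of $\partial\varphi$. By (\ref{basic}),
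\begin{equation}\label{Gb}
G=N\big(b+(1-c)|\partial\varphi|^2\big).
\end{equation}
The form $b$ has $E$ in its radical, and by Lemma \ref{form} it is positive definite on horizontal vectors. So it is a K\"ahler metric on $\PP(V^\circ)$ for every $c\leq c^+$. For $c<1$, the metric $(1-c)b=\partial\bar\partial\log G(x,x)$ is locally the Fubini--Study metric, and
\begin{equation}\label{link}
g_c=(1-c)\,b+(1-c)^2\eta^2 .
\end{equation}

Let $\xi$ be the horizontal vector field, depending on $c$, such that
\[
b(v,\xi)=-\tfrac12\,\partial u(v)\quad\text{for all }v.
\]
It is invariant under $\C^*$, and it lifts the field $-\frac14\operatorname{grad}_bu$ of $\PP(V^\circ)$. We regard it as a time-dependent field on $\Sp^\circ$, the time being $c$.

\begin{lemma}\label{monotone}
For $c<1$, we have $-\frac2{1-c}\,g_c\leq(\partial_c+L_\xi)g_c\leq0$.
\end{lemma}

\pf{Proof} Since $\eta(\xi)=0$, we have $L_\xi\eta(v)=d\eta(\xi,v)=2\im b(v,\xi)=-\im\partial u(v)$. Hence $(\partial_c+L_\xi)\eta=0$.

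Fix $c$ and a horizontal vector $v$, and let $z(t)$ be the complex line $x+tv$ in flat coordinates. As $v$ is orthogonal to $x$, the projection of this curve to $\PP(V^\circ)$ has zero covariant acceleration at $t=0$. So, at $t=0$,
\[
(\partial_c+L_\xi)b\,(v,v)=u_{t\bar t}-\tfrac12\operatorname{Hess}_bu(v,v)=-\re u_{tt}.
\]
Along this fixed curve, and for all values of the parameter, (\ref{second}) reads
\[
\varphi_{tt}+(1-c)\varphi_t^2=\partial\varphi(z''-c\,z'\circ z').
\]
Differentiate with respect to $c$. At the chosen value of $c$ and at $t=0$, we have $\varphi_t=0$ and $z''=c\,z'\circ z'$, so we find
\[
u_{tt}=-\partial\varphi(v\circ v)=-\frac{G(v\circ v,E)}{(1-c)N}.
\]
By Theorem \ref{inequality} and (\ref{Gb}), $(1-c)|u_{tt}|\leq b(v,v)$. Therefore $(\partial_c+L_\xi)((1-c)b)$ lies between $-2b$ and $0$, and we conclude with (\ref{link}). $\square$

\medskip
It remains to show that the trajectories of $\xi$ do not run into the mirrors. Consider a product $V_0\times V_1^\circ\times\cdots\times V_r^\circ$ and a parameter $\kappa_0$ for which $0<c_i<1$ for all $i$. We use the metric $|dz_0|^2\oplus G_1\oplus\cdots\oplus G_r$, and we set $\Lambda=1+\sum_i\big|\log|\delta_i|\big|$.

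\begin{definition}
A real function of $(\kappa,z)$, defined off the mirrors near $(\kappa_0,0)$, is \emph{elementary} if it is a smooth function of $\kappa$, of $z_0$, and of finitely many functions of the following kinds:
\begin{itemize}
\item a homogeneous $W_i$-invariant polynomial of positive degree on $V_i$;
\item $\partial\Psi_i(\theta)$, for a homogeneous $W_i$-equivariant polynomial vector field $\theta$ on $V_i$;
\item $\partial_\kappa\Psi_i$.
\end{itemize}
Here smooth means smooth near $(\kappa_0,0,\ldots,0)$.
\end{definition}

For instance, $\Psi_i=\partial\Psi_i(E_i)/(1-c_i)$ is elementary. By the theorems of Chevalley and Solomon \cite{Humphreys,Solomon}, a holomorphic germ invariant under $\prod W_i$ is a holomorphic function of $\kappa$, $z_0$ and the basic invariants; and an equivariant holomorphic vector field is a combination, with such coefficients, of constant fields on $V_0$ and of gradients of basic invariants. So the real and imaginary parts of invariant holomorphic functions are elementary, and so are those of $\partial\Psi_i(\theta)$ for any equivariant holomorphic field $\theta$.

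\begin{lemma}\label{tame}
An elementary function $f$ extends continuously over the mirrors. Near $(\kappa_0,0)$ it satisfies
\[
|df|\leq C\qquad\text{and}\qquad\big|\langle df,d\log|\delta_i|\rangle\big|\leq C\Lambda\quad(1\leq i\leq r),
\]
where $d$ is the differential with respect to $z$.
\end{lemma}

\pf{Proof} We use induction on the largest rank of a factor $W_i$; there is nothing to prove if $r=0$. By the chain rule, it suffices to treat a function $f$ of one of the three kinds on a single irreducible factor, and to check that it tends to $0$ at the origin. We drop the index of this factor.

Let $p$ be a point of its Euclidean unit sphere. We claim that $f$ is elementary in the chart at $p$, up to taking real and imaginary parts. This is clear for the first kind. For the second, it follows from the formula
\[
\Psi=\frac{\nu}{1-c}+\sum_ja_j\Psi_j
\]
of Lemma \ref{split}. For the third, $\partial_\kappa\Psi$ is the sum of the $\kappa$-derivative of this expression and of $2\re\partial\Psi(\theta)$, where $\theta=(\partial_\kappa\Phi)\circ\Phi^{-1}$ is holomorphic and equivariant. This proves the claim.

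In the same chart, $\delta/\prod_j\delta_j$ is an invariant holomorphic unit, so $\log|\delta|-\sum_j\log|\delta_j|$ is elementary. By the induction hypothesis, the splitting of $G$ and compactness, $f$ is continuous and satisfies both estimates along the unit sphere.

Now let $|z|=1$ and $0<\lambda\leq1$. For the first two kinds, $f(\lambda z)=\lambda^mf(z)$ with $m\geq2-2c$, because invariant polynomials have degree at least two and equivariant fields vanish at the origin. For the third kind,
\[
f(\lambda z)=\lambda^{2-2c}\big(f(z)-h\log\lambda\cdot\Psi(z)\big).
\]
The dilation by $\lambda$ multiplies the metric by $\lambda^{2-2c}$. Hence $f$ and $|df|$ tend to $0$ at the origin. The gradient of $\Psi$ is $2x$, so $\langle d\Psi,d\log|\delta|\rangle$ is constant, and we obtain
\[
\big|\langle df,d\log|\delta|\rangle\big|(\lambda z)\leq C\big(\Lambda(z)+|\log\lambda|\big)\leq C\Lambda(\lambda z).\quad\square
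\]

\pf{Proof of Theorem \ref{shrink}} Fix a point $p$ of the Euclidean unit sphere and a parameter in $[c_0,1]$, and work near them in the chart at $p$. By Lemma \ref{split}, and because $\nu=1$ for $c=1$, the function $\varphi$ is a real-analytic function of $(c,z_0,\Psi_1,\ldots,\Psi_r)$. As in the previous proof, it follows that $u$ is elementary.

By (\ref{Gb}), $G(v,\xi)=-\frac N2\partial u(v)$ for all $v$. So for $i\geq1$ the component of $\xi$ along $V_i$ is
\[
\xi_i=-\frac N{4a_i}\operatorname{grad}_{G_i}u,
\]
which has bounded norm by Lemma \ref{tame}. The component $\xi_0$ is bounded too. Indeed, both $G_0(\cdot,\xi_0)$ and $\partial\varphi(\xi_0)=-\sum_{i\geq1}\partial\varphi(\xi_i)$ are bounded. Moreover, the real-linear map $w\mapsto(G_0(\cdot,w),\partial\varphi(w))$ on $V_0$ depends continuously on $(c,z)$, and it is injective at $p$, since the radical of $G_0$ lies in $\C p$ and $\partial\varphi(p)=1$ there.

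Lemma \ref{tame} now gives $|\xi\cdot\log|\delta||\leq C(1+|\log|\delta||)$ near $p$. By compactness, this holds on the whole unit sphere for $c\in[c_0,1]$, and $\varphi$ and $u$ are bounded there. The function $J=\log|\delta|-\frac12|\HH|\varphi$ descends to $\Sp^\circ$. Along a trajectory of $\xi$,
\[
\left|\frac{dJ}{dc}\right|=\Big|\xi\cdot\log|\delta|-\tfrac12|\HH|\,u\Big|\leq C(1+|J|).
\]
By Gronwall's lemma, trajectories stay in compact subsets of $\Sp^\circ$, in both directions of time. So $\xi$ generates an isotopy $(F_c)_{c_0\leq c\leq1}$. Integrating Lemma \ref{monotone} gives (i). Since $F_c$, $b$ and $\eta$ are smooth up to $c=1$, formula (\ref{link}) gives (ii). $\square$

\section{Curvature of the branched covers}

We begin by explaining how a completed universal cover is read in the charts. Let $M$ be $\Sp$ or $\PP(V)$, and let $M^\circ$ be the complement of the mirrors, endowed with a Riemannian metric. Let $\widehat M$ be the completion of the universal cover of $M^\circ$.

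\begin{definition}
A \emph{model} at $[p]\in M$ is a pointed metric space $(Y,o)$, complete near $o$, with a dense open subset $Y^\circ$, together with an open neighbourhood $U$ of $[p]$ and a number $\rho_0>0$, such that:
\begin{itemize}
\item $Y^\circ$ is a Riemannian manifold whose length metric agrees near $o$ with the metric of $Y$;
\item $B(o,\rho_0)\cap Y^\circ$ is the Riemannian universal cover of $U^\circ=U\cap M^\circ$, and $d(o,\cdot)$ is the lift of a proper continuous function $U\to[0,\rho_0)$ vanishing exactly at $[p]$;
\item $\pi_1(U^\circ)\to\pi_1(M^\circ)$ is injective.
\end{itemize}
\end{definition}

In our two applications, $U$ is conical in the chart at $p$, so that a section $U^\circ\to V^\circ$ induces a homotopy equivalence with $V\setminus\bigcup_{H\ni p}H$. The last condition is then automatic, because the section can be taken to extend to $M^\circ$: use the unit sphere if $M=\Sp$, and the hyperplane $\{\alpha_H=1\}$ for some $H\not\ni p$ if $M=\PP(V)$.

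\begin{lemma}\label{local}
Suppose that there is a model at every point. Then the covering map extends to a continuous map $\widehat M\to M$. The points above $[p]$ correspond bijectively to the components of the preimage of $U^\circ$. They are at mutual distances at least $\rho_0$, and each has a neighbourhood isometric to a neighbourhood of $o$ in $Y$.
\end{lemma}

\pf{Proof} By injectivity, each component of the preimage of $U^\circ$ is a copy of $B(o,\rho_0)\cap Y^\circ$. A path starting at distance $\rho$ from $o$ needs length at least $\rho_0-\rho$ to leave this component. So a small ball around $o$ in $Y$ embeds isometrically as a ball of $\widehat M$, and the centres coming from distinct components are at least $\rho_0$ apart.

Conversely, take a Cauchy sequence in the universal cover. After extraction, its projection converges to some $[p]$ in the compact space $M$. The sequence then eventually stays in one component above $U^\circ$, and converges to its centre. So every point of $\widehat M$ is such a centre, and the lemma follows. $\square$

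\subsection{Flat cones}

For $0<c<1$, let $L$ be the completed universal cover of $(\Sp^\circ,g_c)$, and $Z$ the completed universal cover of $(V^\circ,G)$. Thus $Z$ is the Euclidean cone over $L$. By Berestovskii's theorem \cite[Theorem II.3.14]{BH}, $Z$ is CAT$(0)$ if and only if $L$ is CAT$(1)$.

\pf{Proof of Theorem \ref{cones}} We argue by induction on the rank. In rank one, $L$ is a line. Suppose that $n\geq2$.

Let $0<c<1$, and let $p$ satisfy $\Psi(p)=1$. By Lemma \ref{split}, the chart at $p$ identifies $G$ with a product metric, and $\Psi$ with the squared distance $G_0(x_0,x_0)+\sum a_i\Psi_i$ to the apex of this product. So the unit sphere of the cone $V_0\times Z_1\times\cdots\times Z_r$, with the factors rescaled by the $a_i$, is a model at $[p]$. This cone is CAT$(0)$ by the induction hypothesis, so its unit sphere is CAT$(1)$. By Lemma \ref{local}, $L$ is locally CAT$(1)$, for every $c\in(0,1)$.

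Fix $c_0\in(0,1)$. By Theorem \ref{shrink}(i), the lifts of the maps $F_c$ are bi-Lipschitz, so they extend to the completions. We therefore have a single space $L$, with complete locally CAT$(1)$ length metrics $d_c$, $c_0\leq c<1$, such that
\begin{equation}\label{compare}
\frac{1-c'}{1-c}\,d_c\leq d_{c'}\leq d_c\qquad(c\leq c').
\end{equation}
By Theorem \ref{short}(ii), it suffices to prove that a loop $\gamma$ of $d_{c_0}$-length less than $2\pi$ is shrinkable for $d_{c_0}$. Cut $\gamma$ into very short arcs and replace them one at a time, inside CAT$(1)$ balls, by nearby regular paths of almost no greater length. This reduces us to the case where $\gamma$ is a smooth loop in the universal cover of $\Sp^\circ$, of $d_{c_0}$-length $\ell<2\pi$.

There, $\gamma$ has a smooth null-homotopy. By Theorem \ref{shrink}(ii), all the loops of this homotopy are short for $d_{c_1}$ if $c_1$ is close to $1$. So $\gamma$ is shrinkable for $d_{c_1}$.

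Suppose that $\gamma$ is shrinkable for $d_{c'}$. By (\ref{compare}), its $d_{c'}$-length is at most $\ell$. By Theorem \ref{short}(i), it contracts through loops of $d_{c'}$-length at most $\ell$. By (\ref{compare}) again, it is shrinkable for $d_c$ whenever $c_0\leq c\leq c'$ and
\[
\frac{1-c}{1-c'}<\frac{2\pi}{\ell}.
\]
The right-hand side is larger than $1$ and does not depend on $c'$. So finitely many such steps lead from $c_1$ to $c_0$. $\square$

\subsection{Complex hyperbolic cones}

Fix $c\in(1,c^+]$. In flat coordinates $N=-(c-1)G(x,x)$ is positive, so the metric
\[
(c-1)\,b=-\partial\bar\partial\log\big(-G(x,x)\big)
\]
on $\PP(V^\circ)$ is locally that of complex hyperbolic space, with holomorphic sectional curvature $-4$. This is the metric of Theorem \ref{main}, and $X$ is its completed universal cover. We now prove:

\begin{thm}\label{negative}
The space $X$ is CAT$(-1)$.
\end{thm}

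We need a complex hyperbolic counterpart of Berestovskii's theorem. Let $Z=\C^k\times Z_1\times\cdots\times Z_r$, where the $Z_i$ are as in Theorem \ref{cones}. It is a CAT$(0)$ Euclidean cone, and we write $|z|$ for the distance to its apex. Its regular part $Z^\circ$ has a norm-preserving developing map $\mathrm{dev}:Z^\circ\to\C^m$. The field $ix$ generates an isometric action of $\R$ on $Z$, written $z\mapsto e^{i\theta}z$, which develops to scalar multiplication. In general this action is not periodic.

Let $B=\{z\in Z:|z|<1\}$. Endow $B^\circ=B\cap Z^\circ$ with the pull-back of the complex hyperbolic metric by
\[
z\mapsto\big[\sqrt{1+|z|^2}:\mathrm{dev}(z)\big].
\]
This Riemannian metric is bi-Lipschitz to the flat one. So its length metric extends to a metric $d'$ on $B$, bi-Lipschitz to $d_Z$.

\begin{lemma}\label{hypcone}
The space $(B,d')$ is CAT$(-1)$.
\end{lemma}

\pf{Proof} For $y,z\in Z$, set $\langle y,z\rangle=\frac12(|y|^2+|z|^2-d_Z(y,z)^2)$. For $\lambda,\mu\geq0$, not both zero, let $\lambda y+\mu z$ be the point at the fraction $\mu/(\lambda+\mu)$ of the geodesic $[y,z]$, dilated by $\lambda+\mu$. A geodesic spans a flat, possibly degenerate, triangle with the apex. Together with the CAT$(0)$ inequality, this gives
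\[
|\lambda y+\mu z|^2=\lambda^2|y|^2+2\lambda\mu\langle y,z\rangle+\mu^2|z|^2,\qquad
\langle w,\lambda y+\mu z\rangle\geq\lambda\langle w,y\rangle+\mu\langle w,z\rangle .
\]
On $\C\times Z$, with the diagonal action of $\R$, consider the invariant pairing
\[
[(a,y),(a',z)]=\re(a\overline{a'})-\langle y,z\rangle .
\]
For $z\in B$ set $\hat z=(\sqrt{1+|z|^2},z)$, and define $d$ on $B\times B$ by
\[
\cosh d(y,z)=\max_{|\theta|\leq\pi/2}[\hat y,e^{i\theta}\hat z].
\]
The value at $\theta=0$ is at least $1$, with equality only if $y=z$. The values for $\pi/2\leq|\theta|\leq\pi$ are less than $1$, so the maximum may equally be taken over $|\theta|\leq\pi$. The orbits of $\R$ have angular speed one, so
\begin{equation}\label{orbit}
[\hat z,e^{i\theta}\hat z]\leq\cos\theta\qquad(|\theta|\leq\pi).
\end{equation}
Thus $d$ is symmetric, continuous, and vanishes exactly on the diagonal.

\medskip\noindent
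\underline{Step 1:} $d$ is a CAT$(-1)$ metric. Let $D=d(y,z)>0$, the maximum being attained at $\theta_0$. For $s\in[0,D]$, set
\[
\lambda=\frac{\sinh(D-s)}{\sinh D},\qquad\mu=\frac{\sinh s}{\sinh D},\qquad P_s=\lambda\hat y+\mu e^{i\theta_0}\hat z .
\]
Then $[P_s,P_s]=\lambda^2+2\lambda\mu\cosh D+\mu^2=1$. The first coordinate of $P_s$ has modulus less than $\sqrt2$, since $\lambda+\mu\leq1$, and has an argument $\vartheta$ between $0$ and $\theta_0$. So $P_s=e^{i\vartheta}\widehat{\gamma(s)}$ for a point $\gamma(s)\in B$.

For $w\in B$, we have $\cosh d(w,\gamma(s))=[e^{i\theta}\hat w,P_s]$ for some $\theta$ with $|\theta-\vartheta|\leq\pi/2$. As $|\theta|\leq\pi$ and $|\theta-\theta_0|\leq\pi$, we deduce that
\begin{equation}\label{comparison}
\cosh d(w,\gamma(s))\leq\lambda\cosh d(w,y)+\mu\cosh d(w,z).
\end{equation}
If we had $d(w,y)+d(w,z)<D$, the right-hand side would be less than $1$ for $s=d(w,y)$. So $d$ satisfies the triangle inequality. Applying (\ref{comparison}) to $w=y$ and $w=z$, and then to $w=\gamma(s')$, gives $d(\gamma(s),\gamma(s'))\leq|s-s'|$. So $\gamma$ is a geodesic. Applying it to the points of another geodesic from $y$ to $z$ shows that $\gamma$ is the only one. Finally, (\ref{comparison}) is exactly the CAT$(-1)$ comparison between a vertex of a triangle and a point of the opposite side, which suffices by \cite[Proposition II.1.7]{BH}.

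\medskip\noindent
\underline{Step 2:} $d=d'$. Fix $w\in B$. By the local description used in the proof of Theorem \ref{cones}, a neighbourhood of $w$ in $Z$ is isometric to a neighbourhood of a point $(w_0,0)$ in a product $\C^l\times Z'$ of the same kind. By Lemma \ref{split}, this isometry respects the norm and the local action of $\R$. By (\ref{orbit}), for $z=(z_0,z')$ close to $w$ the maximum defining $d(w,z)$ is attained at a small $\theta$. Hence
\[
\cosh d(w,z)=\Big|\sqrt{1+|w|^2}\sqrt{1+|z|^2}-(w_0,z_0)_{\C^l}\Big| .
\]
If $z$ is regular, this says that $d(w,z)$ is the complex hyperbolic distance between the developed images of $w$ and $z$. The segment joining these images lifts to a path from $w$ to $z$, along which the component $z'$ is only dilated and rotated. This path is regular except possibly at $w$. By density, $d'(w,z)\leq d(w,z)$ for all $z$ close to $w$, and equality holds if $w$ is regular.

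Subdividing a $d$-geodesic, we get $d'\leq d$. Subdividing regular paths, we get $d\leq d'$ on $B^\circ$, hence on $B$. $\square$

\pf{Proof of Theorem \ref{negative}} Consider the chart at $p$. We have $G_0(p,p)=(1-c)N(p)<0$, so $G_0$ is positive definite on the orthogonal complement $V_0'$ of $p$ in $V_0$. The hypersurface $\{z_0\in V_0'\}$ is transverse to $E$, so it gives coordinates on $\PP(V)$ near $[p]$. By Lemma \ref{split}, in these coordinates our metric is $-\partial\bar\partial\log(1-|y|^2)$, where $|y|$ is a constant multiple of the distance to the apex in the flat cone $V_0'\times V_1^\circ\times\cdots\times V_r^\circ$.

Set $Z=V_0'\times Z_1\times\cdots\times Z_r$, suitably rescaled. It is CAT$(0)$ by Theorem \ref{cones}, since $0<c_i<1$. The radial change of variable $y=z/\sqrt{1+|z|^2}$ shows that $(B,d')$, pointed at the apex, is a model at $[p]$. By Lemmas \ref{local} and \ref{hypcone}, the complete length space $X$ is locally CAT$(-1)$.

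Replacing short arcs by regular paths inside small convex balls, we see that every loop in $X$ is homotopic to a loop in the universal cover of $\PP(V^\circ)$. So $X$ is simply connected, and the Cartan--Hadamard theorem \cite[Theorem II.4.1]{BH} applies. $\square$

\section{Application to Artin groups}

We recall the standard dictionary between $A$ and the arrangement \cite{Brieskorn,Deligne}. We have $A=\pi_1(V^\circ/W)$, the pure Artin group $PA=\pi_1(V^\circ)$ has finite index in $A$, and $\Delta^2$ is the class of the loop $e^{2\pi it}z$. If $\Omega$ is a small ball around $p\neq0$, the image of $\pi_1((\Omega\cap V^\circ)/W_p)$ in $A$ is a proper parabolic subgroup, and all proper parabolic subgroups arise in this way.

The group $A$ acts on the universal cover of $V^\circ$, commuting with the action of $\C$ which lifts scalar multiplication. The quotient by $\C$ is the universal cover of $\PP(V^\circ)$. Since the metric is $W$-invariant, $A$ acts by isometries on $X$. The element $\Delta^2$ acts trivially, and $PA/\langle\Delta^2\rangle$ is the deck group.

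\pf{Proof of Theorem \ref{main}} The space $X$ is CAT$(-1)$ by Theorem \ref{negative}. By Lemma \ref{local}, the fibres of $X\to\PP(V)$ are the orbits of $PA$, and each of them is closed and uniformly discrete. So the orbits of $A$ are closed and discrete.

A point above $[p]$ corresponds to a component of the preimage of $U^\circ$. It is therefore fixed by a parabolic subgroup $Q$ attached to $p$, and its stabiliser in $PA$ is $(Q\cap PA)\times\langle\Delta^2\rangle$. This proves (i) and (ii).

Finally, triangulate $\PP(V)$ so that the mirrors form a subcomplex, and lift the interior of each top-dimensional simplex. By Lemma \ref{local}, such a lift extends continuously to the closed simplex, because every point of a simplex has arbitrarily small neighbourhoods meeting the interior in a connected set. The union $K$ of the images is compact and meets every fibre. So $A\cdot K=X$. $\square$

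\medskip\noindent
The next argument is the variant of the \v{S}varc--Milnor lemma used by Charney and Crisp \cite{CC}.

\pf{Proof of Theorem \ref{weak}} Fix $o\in K$. The set $X_P$ is a finite union of subgroups, each of which fixes a point. So the orbit map $g\mapsto go$ is Lipschitz on $\Gamma(A,X_P)$. It is coarsely surjective by cocompactness.

A proper standard parabolic subgroup is the product of its irreducible components, so it is bounded in $\Gamma(A,X_P)$. By Theorem \ref{main}(ii), every point-stabiliser is bounded as well. Given $y,z\in K$, there is $\epsilon>0$ such that $d(y,gz)<\epsilon$ implies $gz=y$. The elements $g$ with this property form a coset of a stabiliser, if there are any. By compactness of $K\times K$, there are $\epsilon_0>0$ and $C$ such that every $g$ with $d(K,gK)\leq\epsilon_0$ has word length at most $C$.

Now cut the geodesic $[o,go]$ into segments of length at most $\epsilon_0$, and choose a translate of $K$ containing each subdivision point, starting with $K$ and ending with $gK$. We find that the word length of $g$ is at most $C(d(o,go)/\epsilon_0+1)$. So the orbit map is a quasi-isometry. Since $X$ is CAT$(-1)$, the graph $\Gamma(A,X_P)$ is hyperbolic. $\square$

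\medskip\noindent
We conclude by comparing $X_P$ with $X_{NP}$.

\begin{prop}\label{unbounded}
If $n\geq3$, the centraliser of each generator $\sigma_s$ has unbounded orbits in $X$. Consequently, the identity of $A$ is not a quasi-isometry between $\Gamma(A,X_P)$ and $\Gamma(A,X_{NP})$.
\end{prop}

\pf{Proof} Otherwise the centraliser fixes a point of $X$, lying above some $[p]$. An element of $PA$ has a winding number around each mirror. If it fixes our point, then by the description of the stabilisers above, this number is the same for all the mirrors not containing $p$.

Choose $t\neq s$ such that $s$ and $t$ do not both fix $p$, and set $T=\{s,t\}$. The square of the Garside element of $A_T$ is pure and commutes with $\sigma_s$. It winds once around the mirrors of $\langle T\rangle$, and not at all around the others. So every mirror not containing $p$ is a mirror of $\langle T\rangle$.

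On the other hand, the span of the normals to the mirrors not containing $p$ is invariant under the reflections in these mirrors, and under $W_p$. By irreducibility it is $V$. Hence $n\leq2$, a contradiction.

The last assertion follows from Theorem \ref{weak}, because the centraliser of $\sigma_s$ is contained in $X_{NP}$. $\square$

\end{document}
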